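\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\setm}{\smallsetminus}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Log}{Log}

\begin{document}
\title{Hexasecant Circles of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 57K10.}
\keywords{Knots, concyclic points, quadrisecants, equivariant cohomology}

\begin{abstract}
A classical theorem says that four points of any nontrivial knot lie on a line. Circles have two more degrees of freedom than lines, so the corresponding question is which knots must have six points on a circle. I answer this for all $C^2$ knots, with no assumption of general position. The unknot and the two trefoils can be placed so that no six of their points are concyclic. No other knot can.
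\end{abstract}
\maketitle

\section{Introduction}\label{sect:intro}

Here a \emph{knot} is an oriented $C^2$ embedded closed curve in the unit sphere $S^3$, and a \emph{circle} is always a round circle. Under stereographic projection, circles become the circles and straight lines of $\R^3$. A \emph{hexasecant circle} of a knot is a circle containing at least six distinct points of the knot. Lines depend on four parameters and circles on six, and each point of contact with a curve uses up one parameter. Hexasecant circles therefore play the part in M\"obius geometry that quadrisecant lines play in affine geometry. They should be isolated on a typical knot, and one cannot hope for a seventh point.

For lines the existence question was settled long ago. E.~Pannwitz~\cite{Pann} found quadrisecants on generic nontrivial polygonal knots in 1933, and H.R.~Morton and D.M.Q.~Mond~\cite{MM} treated generic smooth knots. G.~Kuperberg~\cite{Kup} removed the genericity assumption, and E.~Denne~\cite{Den} showed that the four points can be taken in alternating order.

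Less is known about circles. R.~Langevin and J.~O'Hara~\cite{LO} observed that Kuperberg's theorem gives a circle through four points of a nontrivial knot and any chosen point off it. R.~Budney, J.~Conant, K.~Scannell and D.~Sinha~\cite{BCSS} expressed the Vassiliev invariant of order two as a count of quadrisecants of a long knot. Such lines are circles through five points of the knot, one of them at infinity. G.~Flowers~\cite{Flo} developed this count of five-point circles and began the study of six-point circles. For links, J.~Viro~\cite{Viro} used linking numbers to count the circles that meet six different components. As far as I know, it has remained open which knot types force a hexasecant circle. The answer differs from the answer for lines.

\begin{maintheorem}
Every knot that is neither trivial nor a trefoil has a hexasecant circle. The unknot and both trefoils have representatives with no hexasecant circle.
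\end{maintheorem}

The proof starts with a nontrivial knot $K$ that has no hexasecant circle. Each circle $C$ forms with $K$ a singular link having at most five points of contact. Recording the type of this link and the positions of the contacts maps the six-dimensional space of circles into a space $E$, on which $S^1$ acts by rotating the positions. The space of circles is an open part of a complex quadric. I compute the degree of this quadric by localizing at the fixed points in $E$, which are the nonsingular links. Only a torus knot together with one of its axes can contribute. So $K$ is a $(p,q)$ torus knot, and the computation then shows that $pq(q^2-p^2)$ divides $120$. This leaves just the trefoil.

Contacts can run together as a circle moves. To control this I distinguish essential from inessential arcs between contacts, adapting an idea used for secants by Kuperberg~\cite{Kup} and Denne~\cite{Den}. Cubes of resolutions are familiar from Vassiliev theory, and I.~Nikonov~\cite{Nik} has recently studied secant lines by means of a cubical complex taken modulo degenerate cubes much like the ones below. The localization argument is an integral version of that of M.F.~Atiyah and R.~Bott~\cite{AB}.

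Section~\ref{sect:circles} gives the examples and describes the space of circles. Section~\ref{sect:gaps} defines essential gaps. The space $E$ is built in Section~\ref{sect:E}, and the map into it in Section~\ref{sect:map}. Section~\ref{sect:tethers} uses the JSJ decomposition to show that most links contribute nothing. The Main Theorem is proved in Section~\ref{sect:main}, and Section~\ref{sect:cor} restates it in Euclidean terms. All cohomology has integer coefficients unless noted, and $\e(x)$ means $\exp(2\pi i x)$.

\section{Secant circles}\label{sect:circles}

We begin with the exceptions. Regard $S^3$ as the unit sphere in $\R^4=\C^2$.

\begin{proposition}\label{prop:examples}
For $(p,q)=(1,2)$ or $(2,\pm3)$, the torus knot $t\mapsto(\e(pt),\e(qt))/\sqrt2$ meets each circle in at most five points.
\end{proposition}

\begin{proof}
The knot lies on the torus $|z_1|=|z_2|$. Along a circle parametrized by $s\in\R/\Z$ at constant speed, $z_1$ and $z_2$ are trigonometric polynomials of degree at most one. So $|z_1|^2-|z_2|^2$ has at most four zeros unless the circle lies on the torus. In that case $z_1$ and $z_2$ have constant modulus, which forces $z_j=c_j\e(k_js)$ with $k_j\in\{0,\pm1\}$, not both zero. Such a circle meets the knot in $|k_1q-k_2p|\le5$ points.
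\end{proof}

We use the classical model of the space of circles (see for instance \cite{DR}). Consider the complex affine functions $z(x)=w_0+w_1x_1+\dots+w_4x_4$ on $\R^4$ with $w_1^2+\dots+w_4^2=w_0^2$. Up to scale, the nonzero ones form a quadric $\mathcal Q\subset\C P^4$. The real points of $\mathcal Q$ form a $3$-sphere $\mathcal Q_\R$; each of these functions vanishes at a single point of $S^3$. Every other $z$ vanishes on a circle, which we orient so that linking number with the circle is the winding number of $z$. This identifies $\mathcal Q\setm\mathcal Q_\R$ with the space of oriented circles.

Fix $0<\delta<1$, and let $R$ be the compact oriented $6$-manifold of oriented circles with Euclidean radius at least $\delta$. It is the complement of a tubular neighborhood of $\mathcal Q_\R$. Let $h\in H^2(R)$ be the hyperplane class.

\begin{lemma}\label{lem:degree}
If $y\in H^4(R,\partial R)$ maps to $h^2\in H^4(R)$, then $hy$ takes the value $2$ on the fundamental class $[R,\partial R]$.
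\end{lemma}

\begin{proof}
Since $H^2(\mathcal Q_\R)=0$, the hyperplane class of $\mathcal Q$ comes from a class $\tilde h$ in $H^2(\mathcal Q,\mathcal Q_\R)=H^2(R,\partial R)$. Then $hy=\tilde hy=\tilde hh^2$, and the value of this class is the degree of $\mathcal Q$.
\end{proof}

\section{Singular links and essential gaps}\label{sect:gaps}

\begin{definition}
A \emph{singular link} $\sigma=(A,C)$ consists of a smooth nontrivial knot $A$ and a smooth unknot $C$, both oriented, which meet in finitely many points and have distinct tangent lines at each of them. These points are the \emph{contacts}. If there are none, we call $\sigma$ a \emph{link}. An \emph{isomorphism} is a diffeomorphism of $S^3$ carrying one such pair to another and preserving all orientations.
\end{definition}

If there are $k\ge1$ contacts, we list them in order along $A$ as $x_j$, $j\in\Z$, with $x_{j+k}=x_j$. The arc of $A$ from $x_j$ to $x_{j+1}$ is a \emph{gap}. A contact can be \emph{resolved} by pushing $A$ off $C$ in one of two ways. We label these $0$ and $1$, where changing from $0$ to $1$ raises the linking number by one.

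Suppose an embedded cylinder $D^2\times[0,1]$ meets $C$ in its axis, and meets $A$ in the graph of a function $\zeta$ from $[0,1]$ to the open disk, nonzero at both ends. We call this a \emph{box}. Identify the open disk with $\C$. The contacts in the box are the zeros of $\zeta$, and $\zeta'\neq0$ there. Relative to its ends, a graph with no contact is determined up to isotopy by its winding number. A graph with one contact has the form $\zeta(s)=(s-s_0)w(s)$ with $w$ nowhere zero, so it is determined by the winding number of its $0$-resolution.

\begin{definition}
Let $k\ge2$. A gap is \emph{inessential} if it lies in a box that contains no contacts except the two ends of the gap. All other gaps, including the one gap when $k=1$, are \emph{essential}. A singular link is \emph{reduced} if it has no inessential gap.
\end{definition}

\begin{lemma}\label{lem:gaps}
Suppose the gap from $x_j$ to $x_{j+1}$ is inessential.
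\begin{enumerate}
\item Resolving $x_j$ by $\epsilon\in\{0,1\}$ and resolving $x_{j+1}$ by $\epsilon$ give isomorphic singular links. The isomorphism matches the two surviving ends of the gap and fixes the other contacts.
\item The gap stays inessential when any other contact is resolved. If $k\ge3$ and the gap from $x_{j-1}$ to $x_j$ is also inessential, then resolving $x_j$ leaves an inessential gap from $x_{j-1}$ to $x_{j+1}$.
\item Some gap is essential.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both results have one contact in the box, and their $0$-resolutions have the same winding number.

(2) The other contacts lie outside the box, which proves the first claim. For the second, use (1) to resolve $x_{j+1}$ in place of $x_j$, and apply the first claim.

(3) Suppose that all gaps are inessential. By (2) we may resolve contacts until $k=2$. Let the gaps be $g_1$ and $g_2$. In a box for $g_j$, the horizontal segments from $g_j$ to the axis sweep out an embedded disk. This disk is bounded by $g_j$ and an arc $c_j$ of $C$, and its interior misses $A\cup C$. Thus $A$ has the knot type of $c_1\cup g_2$. If $c_1=c_2$, this curve bounds the second disk. If $c_1\ne c_2$, it is isotopic across that disk to $c_1\cup c_2=C$. Either way $A$ is trivial, a contradiction.
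\end{proof}

\section{The Structure of the Space of Placements}\label{sect:E}

\begin{definition}
A \emph{placement} of $k\ge1$ contacts is a nondecreasing sequence $\theta=(\theta_j)_{j\in\Z}$ of real numbers with $\theta_{j+k}=\theta_j+1$, taken up to adding one integer to all its terms. The \emph{length} of the $j$th gap is $\theta_{j+1}-\theta_j$. Let $P_k$ be the space of placements, and let $P_0$ be a point. For a singular link $\sigma$ with $k$ contacts, put
$$Q_\sigma=I^k\times P_k,\qquad I=[0,1].$$
We write its points as $(f,\theta)$, with one coordinate $f_j$ for each contact.
\end{definition}

The circle $S^1=\R/\Z$ acts on $Q_\sigma$ by adding a constant to $\theta$. For $k\ge1$, the mean of $\theta_1,\dots,\theta_k$ and the gap lengths identify $P_k$ with $S^1\times\Delta^{k-1}$. The automorphisms of $\sigma$ shift the contacts cyclically, through a subgroup $G_\sigma$ of $\Z/k$. A shift by $j$ adds $j/k$ to the mean, so $G_\sigma$ acts freely on $Q_\sigma$.

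Given $\theta$, the inessential gaps of length zero string the contacts together into \emph{blocks}. A \emph{slice} for $\theta$ is the set of all $f\in I^k$ having prescribed sums over the blocks.

Fix a finite set $\mathcal S$ of isomorphism classes of singular links, closed under resolving contacts.

\begin{proposition}\label{prop:E}
There are compact $S^1$-spaces $E^0\subset E^1\subset\cdots$, and an equivariant map $a_\sigma:Q_\sigma\to E^k$ for each $\sigma$ in $\mathcal S$ with $k$ contacts, which obey three rules.
\begin{enumerate}
\item[(I)] The maps are compatible with isomorphisms of singular links.
\item[(F)] If $f_j\in\{0,1\}$, then $a_\sigma(f,\theta)$ is unchanged on resolving $x_j$ by $f_j$ and deleting that contact from $f$ and $\theta$.
\item[(M)] For each $\theta$, the map $a_\sigma(\cdot,\theta)$ is constant on slices.
\end{enumerate}
The space $E^0$ consists of one fixed point for each link in $\mathcal S$. The space $E^k$ is formed from $E^{k-1}$ by attaching $Q_\sigma/G_\sigma$ along $(\partial I^k\times P_k)/G_\sigma$, once for each reduced class $\sigma$ with $k$ contacts.
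\end{proposition}

\begin{proof}
We use induction on $k$. Since resolutions at different contacts commute, rule (F) defines $a_\sigma$ on $\partial I^k\times P_k$. If $\sigma$ is reduced, this is the attaching map, and (M) asks for nothing.

Now suppose $\sigma$ is not reduced. We first check that for each $\theta$ and each slice $T$, the map is constant on $T\cap\partial I^k$. When a contact is resolved, Lemma~\ref{lem:gaps}(2) shows that the rest of its block still lies in one block. So by induction the map is constant on the intersection of $T$ with each facet. This is enough if $T$ lies in a facet. It is also enough if $\dim T\ge2$, for then $T\cap\partial I^k$ is connected. The remaining case is a segment along which $(f_j,f_{j+1})$ runs from $(\epsilon,t)$ to $(t,\epsilon)$, with $\epsilon\in\{0,1\}$. Its ends have the same image by Lemma~\ref{lem:gaps}(1).

Let $Y_\sigma\subset Q_\sigma$ be the set where $f\in\partial I^k$ or some inessential gap has length zero. Rules (F) and (M) now define $a_\sigma$ on $Y_\sigma$. It is continuous: if the $j$th gap is inessential and has length zero, we reach $\partial I^k$ by moving as much of $f_{j+1}$ as possible into $f_j$.

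It remains to retract $Q_\sigma$ onto $Y_\sigma$. In the affine hull of $\Delta^{k-1}$, let $b$ be the point that gives length $-1$ to each essential gap and equal positive lengths to the inessential gaps. By Lemma~\ref{lem:gaps}(3), $b$ lies outside the simplex. Push each point of $I^k\times\Delta^{k-1}$ radially away from $((\frac12,\dots,\frac12),b)$ as far as it can go, keeping the mean of $\theta$ fixed. The essential gaps grow during this motion, so it ends in $Y_\sigma$. Points of $Y_\sigma$ do not move. This is a deformation retraction which commutes with $S^1$ and with isomorphisms, and composing with it extends $a_\sigma$ to $Q_\sigma$.
\end{proof}

The same induction builds line bundles. Suppose each $Q_\sigma$ carries an equivariant complex line bundle $\Lambda_\sigma$. Call these \emph{coherent} if the fibers over points related by (I), (F) or (M) are identified continuously and equivariantly, in such a way that the identifications agree with one another and with the isomorphisms of Lemma~\ref{lem:gaps}(1).

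\begin{lemma}\label{lem:descent}
Coherent bundles are the pullbacks under the maps $a_\sigma$ of an equivariant line bundle on $\bigcup E^k$, compatibly with the identifications. If the bundles are given only for $k\le m$, and the identifications (M) only for $k<m$, we still obtain a bundle on $E^m$ with the given fibers over $E^0$.
\end{lemma}

\begin{proof}
For reduced $\sigma$, attach $\Lambda_\sigma/G_\sigma$ along with $Q_\sigma/G_\sigma$. For any other $\sigma$, the argument above identifies $\Lambda_\sigma$ over $Y_\sigma$ with the pullback of the bundle already built. This isomorphism extends over $Q_\sigma$, because $Y_\sigma$ is an $(S^1\times G_\sigma)$-equivariant deformation retract. At the last stage only the reduced $\sigma$ are needed.
\end{proof}

Here is the main example. A vector of $\mathcal L_\sigma$ over $(f,\theta)$ is a complex function $\xi$ on the tuples $(t_1,\dots,t_k)$ with $t_j\in\theta_j+\Z$, such that adding $1$ to $t_j$ multiplies $\xi$ by $\e(f_j)$. Let $F$ be the sum of the $f_j$ plus the linking number of the resolution $(0,\dots,0)$. For $s\in\R$ put
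$$(s\cdot\xi)(t_1+s,\dots,t_k+s)=\e(sF)\,\xi(t_1,\dots,t_k).$$
Then $s=1$ acts trivially, so this is an action of $S^1$. If $f_j$ is an integer then $\xi$ does not depend on $t_j$, which gives (F). Restricting $\xi$ to tuples that are constant on blocks gives (M). The number $F$ is unchanged in both cases. These bundles are coherent, since every identification is given by evaluating at matching tuples. We obtain an equivariant bundle $\mathcal L$ whose weight at the fixed point $L\in E^0$ is the linking number $\lk L$.

From now on write $E=E^5$. Let $u$ be the generator of $H^2_{S^1}(\mathrm{pt})$. The equivariant Chern class $c\in H^2_{S^1}(E)$ of $\mathcal L$ restricts to $(\lk L)u$ at $L$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item The restriction $H^6_{S^1}(E)\to H^6_{S^1}(E^0)=\bigoplus_L\Z u^3$ has finite kernel, and its cokernel is killed by $60$.
\item Every class in $H^2_{S^1}(E^3)$ extends to $E$.
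\item $H^n(E^2)=0$ for $n\ge4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ge1$, each of $S^1$ and $G_\sigma$ acts freely on $Q_\sigma$, and $Q_\sigma/S^1=I^k\times\Delta^{k-1}$. The Thom isomorphism therefore gives
$$H^n_{S^1}(E^k,E^{k-1})\cong\bigoplus_\sigma H^n_{G_\sigma}(I^k,\partial I^k)\cong\bigoplus_\sigma H^{n-k}(G_\sigma;\Z^{\mathrm{sgn}}).$$
The sum is over the reduced classes with $k$ contacts, and $G_\sigma$ acts on the coefficients by the sign of the permutation.

For $n=6$ and $1\le k\le5$ these groups are finite. For $n=7$ they are killed by $k$. When $n=7$ and $k=4$ they are even killed by $2$: the odd cohomology of a finite cyclic group is $0$ with trivial coefficients $\Z$, and is $\Z/2$ with twisted ones. So $H^6_{S^1}(E,E^0)$ is finite, and $H^7_{S^1}(E,E^0)$ is killed by $1\cdot2\cdot3\cdot2\cdot5=60$. This proves (1).

For $n=3$ and $k\ge4$ the groups vanish, which proves (2). Finally, $Q_\sigma/G_\sigma$ fibers over a circle with fiber $I^k\times\Delta^{k-1}$. Hence $H^n(E^k,E^{k-1})=0$ for $n>k+1$, which proves (3).
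\end{proof}

\section{Knots without Hexasecant Circles}\label{sect:map}

Let $K$ be a nontrivial knot with no hexasecant circle, and let $\gamma:\R/\Z\to S^3$ be a regular parametrization. Since $K$ is $C^2$, the radii of the circles through three of its points have a positive lower bound. Choose $\delta$ below this bound, so that circles in $\partial R$ meet $K$ at most twice. This section proves the following.

\begin{proposition}\label{prop:map}
For a suitable set $\mathcal S$, in which every knot $A$ is isotopic to $K$, there is a map $g:(R,\partial R)\to(E,E^2)$ with $c_1(g^*\mathcal L)=\pm h$.
\end{proposition}

A circle may be tangent to $K$ to any order, so we compare it with perturbations of $K$. By a \emph{curve} we mean a smooth map $\R/\Z\to\R^4\setm\{0\}$, projected radially to $S^3$. Convex combinations of nearby curves then make sense.

\begin{lemma}\label{lem:box}
There are $\eta\in(0,1)$ and a convex $C^1$-neighborhood $\mathcal U$ of $\gamma$, consisting of knots isotopic to $K$, with the following property. Let $C\in R$, and let $J$ be an interval of length at most $\eta$ over which some curve of $\mathcal U$ meets $C$. If $\beta\in\mathcal U$ misses $C$ at the ends of $J$, then $\beta(J)$ is the graph in a box. The same box serves for all curves of $\mathcal U$ that agree with $\beta$ outside $J$.
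\end{lemma}

\begin{proof}
The circles of $R$ can be straightened near any of their points by coordinates with uniformly bounded distortion. Consider a ball of small fixed radius about such a point, near $K$. If $\mathcal U$ is small, each of its curves meets this ball in a single arc, and all these arcs have nearly the same constant direction. Choose a linear height function whose slope is bounded away from zero both in that direction and along $C$. The arcs are then graphs of bounded slope over $C$. When $\eta$ and $\mathcal U$ are small compared with the ball, a cylinder about $C$ between the heights of the ends of $\beta(J)$ is the required box.
\end{proof}

\begin{definition}
A \emph{chart} for $C\in R$ is a finite family $\mathcal J$ of disjoint closed intervals in $\R/\Z$, each of length at most $\eta$, whose interiors cover $\gamma^{-1}(C)$.
\end{definition}

Curves close enough to $\gamma$ meet $C$ only over slightly smaller intervals. If two such curves $\beta$ and $\beta'$ miss $C$, let $n_J(\beta,\beta')$ be the signed number of times that the linear homotopy between them crosses $C$ over $J$. These numbers are additive. So each such curve defines a point $[\beta]$ in an affine lattice modeled on $\Z^{\mathcal J}$, with $[\beta']-[\beta]=(n_J(\beta,\beta'))_J$. This lattice is locally constant in $C$. Call a curve \emph{simple} if it forms with $C$ a singular link having at most one contact over each interval. The resolutions of a simple curve are the vertices of a unit cube of the lattice, whose dimension is the number of contacts.

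\begin{lemma}\label{lem:cubes}
Let $\mathcal J$ be a chart for every $C$ in a compact subset of $R$. The following hold for all such $C$.
\begin{enumerate}
\item Two simple curves that are close enough to $\gamma$ and have the same cube give isomorphic singular links. The isomorphism matches contacts lying over the same interval.
\item Suppose $\beta_1,\dots,\beta_m$ miss $C$ and are closer still to $\gamma$. Then each unit cube in the smallest coordinate parallelepiped containing the $[\beta_a]$ comes from a simple curve to which (1) applies.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix cutoff functions that are supported inside the intervals and equal to $1$ on the smaller intervals. Splicing with these functions keeps curves $C^1$-close to $\gamma$, provided that they start close enough.

(1) Use the cutoffs to make the two curves agree outside the intervals. This creates no contacts. Then change one interval at a time, using Lemma~\ref{lem:box} and the classification of graphs in a box. Over an interval where no curve of $\mathcal U$ meets $C$, use the linear homotopy.

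(2) After a small perturbation, the linear homotopy from $\beta_a$ to $\beta_b$ passes through $C$ one nontangential contact at a time. Over each $J$ it realizes every integer and every unit step between $[\beta_a]_J$ and $[\beta_b]_J$. Choose the required curve over each interval and splice.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:map}]
{\bf Step 1: choices.} Each $C\in R$ has a chart with at most five intervals, each of length at most $\eta/100$. Two intervals suffice if $C\in\partial R$. A chart for $C$ also serves for nearby circles. Since $\dim R=6$, we can cover $R$ by finitely many open sets $V$, no eight of whose closures meet, with one such chart valid on each $\overline V$. We can also arrange that the sets $V$ meeting $\partial R$ have charts with at most two intervals. On the intersection of two closures, the intersections of intervals with nonempty interior form a further chart, the \emph{common refinement}.

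Next choose finitely many curves $\gamma_a$ and a partition of unity $\rho_a$ on $R$, such that $\gamma_a$ misses all circles in the support of $\rho_a$. Take the $\gamma_a$ so close to $\gamma$ that Lemma~\ref{lem:cubes}(2) applies to all our charts and their common refinements. In each chart put
$$f(C)=\sum_a\rho_a(C)\,[\gamma_a].$$
This is a point of the real affine space spanned by the lattice.

Let $U(C)$ be the union of the intervals belonging to those $V$ with $C\in\overline V$. It is a union of at most $35$ intervals, so it is not all of $\R/\Z$. Hence there is a smooth nondecreasing function $\Theta_C:\R\to\R$, with $\Theta_C(t+1)=\Theta_C(t)+1$, that is constant on each lift of each of these intervals. We have $U(C')\subset U(C)$ for $C'$ near $C$, and the conditions on $\Theta_C$ are convex. So a partition of unity lets us take $\Theta_C$ to depend continuously on $C$ in the $C^1$ topology.

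{\bf Step 2: the map.} Let $C\in V$. The point $f(C)$ lies in the relative interior of a unique unit cube. Lemma~\ref{lem:cubes} assigns a singular link $\sigma$ to this cube. Let $f\in I^k$ be the position of $f(C)$ in the cube, and let $\theta$ be the placement given by the values of $\Theta_C$ at the contacts. Define
$$g(C)=a_\sigma(f,\theta).$$
The class of $\sigma$ for a given cube is locally constant in $C$, since a M\"obius transformation near the identity carries $C$ to any nearby circle. By compactness only finitely many classes occur, in our charts and in their common refinements. Let $\mathcal S$ consist of these classes and all their partial resolutions. By rule (F) the formula is continuous on $V$.

We must check that passing to a common refinement does not change $g(C)$. The coarse coordinates of $f(C)$ are the sums of its fine coordinates. A simple curve for the fine chart may have several contacts over a coarse interval $J$. By Lemma~\ref{lem:box}, the gaps between them over $J$ are inessential. These gaps have length zero, because $\Theta_C$ is constant on $J$. By rule (M) we may redistribute the corresponding $f_j$ so that at most one is not an integer. By rule (F) we may then resolve the others. What remains is the formula for the coarse chart.

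Thus $g$ is well defined and continuous. The original charts show that $g(R)\subset E^5$ and $g(\partial R)\subset E^2$.

{\bf Step 3: the bundle.} Where $\rho_a>0$, the bundle $g^*\mathcal L$ has the nowhere zero section
$$\xi_a(t)=\e\Big(\sum_J\big(f(C)-[\gamma_a]\big)_J\,t_J\Big),\qquad t_J\in\Theta_C(J)+\Z.$$
It does not depend on the chart. The transition functions are
$$\xi_a/\xi_b=\e\Big(\sum_Jn_J\,\Theta_C(J)\Big),\qquad n_J=n_J(\gamma_a,\gamma_b).$$

Now let $[z]\in\mathcal Q$ represent $C$, and put $r(t)=r_{ab}(t)=z(\gamma_b(t))/z(\gamma_a(t))$. Evaluation at $\gamma_a(0)$ trivializes the tautological bundle where $\rho_a>0$. So the functions $r_{ab}(0)$ form a cocycle with Chern class $\pm h$.

If the $\gamma_a$ are close enough to $\gamma$, then $r$ has positive real part outside the interiors of the intervals, and it winds $n_J$ times over $J$. The measure $d\Theta_C$ vanishes on the intervals. Using the principal logarithm, we may therefore define
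$$\alpha_{ab}=\int_0^1\Theta_C\,\frac{dr}{r}+\int_0^1\Log r\,d\Theta_C.$$
These functions of $C$ are continuous and form an additive cocycle. By a partition of unity they form a coboundary.

Let $\ell$ be a continuous logarithm of $r$ on $\R$, and put $N=\sum n_J$. Integration by parts gives
$$\int_0^1\Theta_C\,\frac{dr}{r}+\int_0^1\ell\,d\Theta_C=\ell(1)+2\pi iN\Theta_C(0).$$
Outside the intervals we have $\ell=\Log r+2\pi im$, where the integer $m$ jumps by $n_J$ across $J$. Hence
$$\int_0^1m\,d\Theta_C\equiv N\Theta_C(0)-\sum_Jn_J\Theta_C(J)\pmod\Z.$$
Together these give $\exp\alpha_{ab}=r_{ab}(0)\,\xi_a/\xi_b$. So the cocycles $\xi_a/\xi_b$ and $r_{ab}(0)^{-1}$ are cohomologous, and $c_1(g^*\mathcal L)=\pm h$.
\end{proof}

\section{Positions of Tethers}\label{sect:tethers}

\begin{definition}
A link $(A,C)$ is \emph{special} if $A$ is a regular fiber and $C$ is an exceptional fiber of a Seifert fibration of $S^3$. In that case $A$ is a $(p,q)$ torus knot, and the linking number is $\pm p$ or $\pm q$.
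\end{definition}

In this section $L=(A,C)$ is a link that is not special and has $\lk L\ne0$. Its exterior $X$ is irreducible and has incompressible boundary. Our aim is a class in $H^2_{S^1}(E)$ that singles out $L$ among the fixed points.

\begin{definition}
A \emph{tether} is a homotopy class of paths in $X$ from the torus around $A$ to the torus around $C$, together with a lift to the universal cover of $A$ of the point of $A$ beside the start of the path. The ends may slide on the tori, and the lift follows. We write $t+1$ for the tether $t$ with its lift advanced by one turn.
\end{definition}

The next result says that a tether has a preferred position along $A$.

\begin{proposition}\label{prop:position}
There is a real function $d$ on tethers such that $d(t+1)=d(t)+1$, and such that the differences $d(t)-d(t')$ are preserved by all automorphisms of $L$.
\end{proposition}

We use the JSJ decomposition of $X$ \cite{JS,Joh}, whose pieces are hyperbolic or Seifert fibered by Thurston's theorem. We need two facts about a piece $N$, both proved in \cite[\S\S2--3]{Bud}.

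First, each component of the closure of $S^3\setm N$ is a solid torus or a nontrivial knot exterior. Replacing the knot exteriors by solid tori, with the same null-homologous slopes, re-embeds $N$ as the exterior of a link in $S^3$. The cores of the new solid tori form an unlink.

Second, by a theorem of G.~Burde and K.~Murasugi~\cite{BM}, a link with Seifert fibered exterior is of one of two kinds. Either it is a union of fibers of a Seifert fibration of $S^3$, and then any two components have nonzero linking number. Or it is a \emph{key chain}, consisting of an unknotted ring and some of its meridians.

\begin{lemma}\label{lem:pieces}
Let $N$ be a Seifert fibered piece. Suppose that one complementary region $V$ is a solid torus containing $A$ but not $C$. Then one of the following holds.
\begin{enumerate}
\item $N$ is a cable space, fibered over an annulus with one cone point, and $N\cup V$ is a solid torus. If $N=X$, then $L$ is special.
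\item $N$ is the product of a circle and a planar surface with at least three boundary curves, and its fibers are meridians of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the region containing $C$. By incompressibility, the other regions $X_1,\dots,X_r$ are nontrivial knot exteriors. If $W$ is a solid torus then it is unknotted, since $C$ is an unknot that does not lie in a ball in $W$. In that case the core of $W$ has winding number zero in each knotted solid torus $S^3\setm\operatorname{int}X_j$.

Let $v,w,e_1,\dots,e_r$ be the components of the link obtained by re-embedding. Whether $W$ is a solid torus or a knot exterior, we see that $w,e_1,\dots,e_r$ have pairwise linking numbers zero. So if $r\ge1$, the link is a key chain with ring $v$, and (2) holds.

If $r=0$, then $v$ and $w$ are fibers of a Seifert fibration of $S^3$, and $w$ is unknotted. Its exterior $N\cup V$ is a solid torus, with at most one exceptional fiber. A piece is not $T^2\times I$, so there is an exceptional fiber and it is not $v$. Thus $N$ is a cable space. If $N=X$, then $A=v$ is a knotted regular fiber, so the unknot $C=w$ is an exceptional fiber.
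\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:position}]
Let $G=\pi_1X$. Let $P=\langle\mu,\lambda\rangle$ be the peripheral subgroup of $A$, and let $P_C$ be that of $C$. Since $P_C$ is its own normalizer, tethers correspond to the conjugates of $P_C$, taken modulo conjugation by $\mu$. Orient $\lambda$ so that conjugation by it acts as $t\mapsto t+1$. Define $\nu:P\to\Z$ by $\nu(\lambda)=1$ and $\nu(\mu)=0$.

Let $\Gamma$ be the group of automorphisms of $G$ that fix $P$ pointwise and are induced by automorphisms of $L$. Conjugations by elements of $P$ are central in $\Gamma$. It is enough to find a homomorphism $\tau:\Gamma\to\R$ with two properties:
\begin{enumerate}
\item[(a)] conjugation by $x\in P$ is sent to $\nu(x)$;
\item[(b)] $\tau$ vanishes on every element that preserves a conjugate of $P_C$.
\end{enumerate}
Indeed, we can then choose one conjugate $H$ in each $\Gamma$-orbit and set $d(\varphi H)=\tau(\varphi)$.

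It is even enough to find $\tau$ on a subgroup of finite index that contains the conjugations by $P$. For the transfer of $\varphi\in\Gamma$ is a product of conjugates of powers of $\varphi$, whose exponents add up to the index. Composing $\tau$ with the transfer and dividing by the index therefore keeps (a) and (b).

Each torus in $S^3$ has two distinguished slopes, those which are null-homologous on one side. So after passing to finite index, our diffeomorphisms preserve every JSJ torus and act trivially on its homology.

Let $M$ be the piece next to $A$. If $M$ is a cable space then $M\neq X$, because $L$ is not special. In this case let $M'$ be the next piece. Lemma~\ref{lem:pieces} applies to whichever of $M$ and $M'$ are Seifert fibered.

Suppose one of them is of type (2) with $r\ge2$. Replace $X_2,\dots,X_r$ by solid tori with the same null-homologous slopes. This kills the commutator subgroups of their fundamental groups and turns the piece into the product of a circle and a pair of pants. The other remaining pieces are unchanged. Our automorphisms descend to the new manifold, and a homomorphism satisfying (a) and (b) there pulls back to one for $X$.

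We may thus assume that each of $M$ and $M'$ is hyperbolic, a cable space, or a circle times a pair of pants. In each case, the diffeomorphisms acting trivially on the homology of the boundary induce only finitely many outer automorphisms. For a hyperbolic piece this is Mostow rigidity. For the others, the base orbifold has finite mapping class group, and vertical twists are detected on the boundary (see \cite[\S25]{Joh}). Passing to finite index again, we assume that the outer automorphisms induced on $\pi_1M$ and $\pi_1M'$ are trivial.

In the group of each of these pieces, a peripheral subgroup is its own normalizer. Two distinct peripheral subgroups meet exactly in the center, which is trivial or is generated by the fiber. Consider the Bass--Serre tree of the decomposition, with a leaf added for each conjugate of $P$ or $P_C$. An element $\varphi$ as in (b) fixes the whole path from $P$ to a conjugate of $P_C$.

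Every $\varphi$ acts on $\pi_1M\supset P$ as conjugation by some $x\in P$, which is unique modulo the center.

{\bf Case 1:} $M$ is not a cable space. The center is trivial or is generated by $\mu$, so we may define $\tau(\varphi)=\nu(x)$. This satisfies (a). If $\varphi$ is as in (b), it preserves a second peripheral subgroup of $\pi_1M$. Then $x$ is central and $\tau(\varphi)=0$.

{\bf Case 2:} $M$ is a cable space, with fiber $\phi$. Choose $\pi_1M'$ adjacent to $\pi_1M$ in the tree, along the edge group $H\cong\Z^2$. Following $\varphi$ by conjugation by $x^{-1}$ gives an automorphism that is the identity on $\pi_1M$. It therefore acts on $\pi_1M'$ as conjugation by some $y\in H$. The pair $(x,y)$ is unique modulo $(\phi,\phi^{-1})$ and the center of $\pi_1M'$, and it depends homomorphically on $\varphi$.

The fibers of adjacent Seifert pieces have different slopes. So there is a homomorphism $\chi:H\to\R$ that kills the center of $\pi_1M'$ and has $\chi(\phi)=\nu(\phi)$. Define $\tau(\varphi)=\nu(x)+\chi(y)$. This is well defined and satisfies (a).

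Let $\varphi$ be as in (b). Its fixed path leaves $\pi_1M$ by an edge $wHw^{-1}$ with $w\in\pi_1M$. Thus $x$ is central in $\pi_1M$, and we may take $x=1$. Then $\varphi(w)=w$, so $\varphi$ acts on $w(\pi_1M')w^{-1}$ as conjugation by $wyw^{-1}$. It also fixes the next edge of the path. Hence $y$ is central in $\pi_1M'$, and $\tau(\varphi)=0$.
\end{proof}

\begin{proposition}\label{prop:v}
Suppose that $L\in E^0$ is not special and $\lk L\neq0$. There are an integer $n>0$ and a class $v\in H^2_{S^1}(E)$ that restricts to $nu$ at $L$ and to $0$ at the other points of $E^0$.
\end{proposition}

\begin{proof}
Let $\sigma$ in $\mathcal S$ have $k\le3$ contacts, and let $\epsilon\in\{0,1\}^k$ be a vertex whose resolution is $L$. At each resolved contact there is a short segment from $A$ to $C$. Lifting these in order gives tethers $t_j$ with $t_{j+k}=t_j+1$. Put $d_j=d(t_j)$. By Proposition~\ref{prop:position} these numbers are well defined up to a common constant, and $d_{j+k}=d_j+1$. They are compatible with isomorphisms and with resolving contacts.

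If the $j$th gap is inessential, the horizontal segments in its box slide $t_j$ to $t_{j+1}$. In that case $d_j=d_{j+1}$.

These properties of the differences $d_{j+1}-d_j$, for all $\sigma$ and $\epsilon$, form a finite system of linear equations with integer coefficients. It has a real solution, so it has a rational one. We may therefore assume that all $d_j$ lie in $\frac1n\Z$, for some $n>0$.

On the set $0<\|f-\epsilon\|_1<\frac12$ in $Q_\sigma$ define
$$\psi(f,\theta)=\e\bigg(n\sum_{j=1}^k\frac{|f_j-\epsilon_j|}{\|f-\epsilon\|_1}\,(\theta_j-d_j)\bigg).$$
This does not depend on the representative of $\theta$, on the common constant in $\frac1n\Z$, or on the numbering of the contacts. It has weight $n$ under $S^1$.

Take the product bundle of weight $n$ over the sets $\|f-\epsilon\|_1<\frac12$, for all such vertices $\epsilon$. Take the product bundle of weight $0$ over the set where $f$ is none of these vertices. Glue the two so that the section $1$ of the second bundle becomes the section $\psi$ of the first. The resulting equivariant bundles $\Lambda_\sigma$ are compatible with (I) and (F).

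If $k=1$, then $\psi=\e(n\theta_1)$. The same formula holds if $k=2$ and an inessential gap has length zero. In both situations the section $1$ extends over the vertices to a nowhere zero invariant section. This section provides the identifications (M) for $k=2$, and they agree with (I) and (F).

Lemma~\ref{lem:descent} now gives an equivariant line bundle on $E^3$, with weight $n$ at $L$ and weight $0$ at the other fixed points. By Lemma~\ref{lem:local}(2), its Chern class extends to $E$.
\end{proof}

\section{Main Result}\label{sect:main}

\begin{theorem}[Main Theorem]\label{thm:main}
A knot type has a $C^2$ representative with no hexasecant circle if and only if it is the unknot or a trefoil.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:examples} gives the representatives. Conversely, let $K$ be a nontrivial knot with no hexasecant circle, and take the map $g$ of Proposition~\ref{prop:map}.

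By Lemma~\ref{lem:local}(3) we have $H^6(E)\cong H^6(E,E^2)$. Let $\langle\,\cdot\,\rangle$ denote the composite
$$H^6_{S^1}(E)\longrightarrow H^6(E)\cong H^6(E,E^2)\xrightarrow{\ g^*\ }H^6(R,\partial R)=\Z,$$
where the first map forgets the action. It vanishes on torsion classes and on multiples of $u$. Since $H^4(E^2)=0$, the class $c_1(\mathcal L)^2$ comes from $H^4(E,E^2)$. Pulling back a lift by $g$ and applying Lemma~\ref{lem:degree}, we get
$$\langle c^3\rangle=\pm2.$$

By Lemma~\ref{lem:local}(1), for each $L\in E^0$ there is a class $\omega_L\in H^6_{S^1}(E)$ that restricts to $60u^3$ at $L$ and to $0$ at the other points of $E^0$. Put $N_L=\langle\omega_L\rangle\in\Z$ and $\ell_L=\lk L$. For any integer $m$, the class
$$60\,c\,(c^2-m^2u^2)-\sum_L\ell_L(\ell_L^2-m^2)\,\omega_L$$
vanishes on $E^0$, so it is torsion. Therefore
\begin{equation}\label{eq:sum}
\sum_LN_L\,\ell_L(\ell_L^2-m^2)=\pm120.
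\end{equation}

Suppose that $L$ is not special and $\ell_L\ne0$. With $v$ and $n$ as in Proposition~\ref{prop:v}, the class $n\omega_L-60vu^2$ vanishes on $E^0$. So it is torsion, and $N_L=0$. Thus only special links contribute to \eqref{eq:sum}.

It follows that some special link occurs, so up to mirror image $K$ is a $(p,q)$ torus knot with $2\le p<q$ coprime. All the special links in $\mathcal S$ then have $\ell_L=\pm p$ or $\pm q$. Taking $m=q$ in \eqref{eq:sum} shows that $p(q^2-p^2)$ divides $120$. Taking $m=p$ shows that $q(q^2-p^2)$ does too. Since $p$ and $q$ are coprime,
$$pq(q^2-p^2)\ \text{ divides }\ 120.$$
We have $p(q-p)\ge q-1$ and $q+p\ge q+2$. So for $q\ge5$ the left side is at least $4\cdot5\cdot7=140$. For $(p,q)=(3,4)$ it is $84$, which does not divide $120$. Hence $(p,q)=(2,3)$, and $K$ is a trefoil.
\end{proof}

\section{Corollaries to the Main Theorem}\label{sect:cor}

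Stereographic projection turns the theorem into a statement about Euclidean space.

\begin{corollary}\label{cor:euclid}
Let $K\subset\R^3$ be a $C^2$ knot that is neither trivial nor a trefoil. Then six distinct points of $K$ lie on a circle or on a line. If no six points of $K$ are collinear, then six of them lie on a Euclidean circle.\qed
\end{corollary}

A typical curve has no line through five of its points. However, inverting a closed knot at each of its points in turn gives a one-parameter family of long knots, and quintisecants may appear in such a family. With only the exceptions already found, they must.

\begin{corollary}
Let $K$ be as in Corollary~\ref{cor:euclid}. There is a point $x\in K$ such that inversion centered at $x$ carries $K\setm\{x\}$ to a long knot with a quintisecant. The unknot and the trefoils have representatives with no such point.
\end{corollary}

\begin{proof}
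Inversion at $x$ exchanges straight lines with the circles and lines through $x$. So the quintisecants of the long knot correspond to the hexasecant circles of $K$ through $x$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
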